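\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\newcommand{\dvol}{\,dV}
\newcommand{\hg}{\widehat{g}}
\newcommand{\bv}{\overline{v}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dl}{\,\frac{d\lambda}{\lambda}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Obata's theorem for $Q$-curvatures of real order]{Obata's theorem for $Q$-curvatures of real order in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed Einstein $n$-manifold with positive scalar curvature, every conformal metric with constant $Q$-curvature of order $2\gamma$ is Einstein, provided $1<\gamma\leq(\frac12-\delta)n$ and $n$ is large in terms of $\delta>0$.
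The number $\gamma$ need not be an integer.
Thus Obata's theorem holds for each real order greater than two in all but finitely many dimensions.
The proof rests on two sharp estimates for the scalar curvature of such a metric, which hold for all $n\geq5$ and all $\gamma\in(1,\frac n2)$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A theorem of Obata~\cite{Obata} states that the only constant scalar curvature metrics in the conformal class of a closed Einstein manifold $(M^n,g)$ are the Einstein metrics.
His proof comes down to one identity.
Suppose that $\Ric=(n-1)g$, and let $J(v)$ be $\frac{1}{2(n-1)}$ times the scalar curvature of $v^{-2}g$, so that
\begin{equation}
\label{eqn:J}
J(v)=v\Delta v-\frac n2|\nabla v|^2+\frac n2v^2=v^2\Bigl(\Delta\log v-\frac{n-2}{2}|\nabla\log v|^2+\frac n2\Bigr).
\end{equation}
The trace-free Hessian $E$ of $v$ satisfies $\Div(v^{1-n}E)=\frac{n-1}{n}v^{-n}\nabla J(v)$.
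Pairing with $\nabla v$ gives
\begin{equation}
\label{eqn:obata}
\int_M v^{1-n}|E|^2\dvol=-\frac{n-1}{n}\int_M v^{-n}\nabla J(v)\cdot\nabla v\dvol ,
\end{equation}
and so $E$ vanishes when $J(v)$ is constant.

The scalar curvature is the case $\gamma=1$ of the $Q$-curvature of order $2\gamma$.
On the round sphere, the metrics for which this curvature is constant were classified by Lin~\cite{Lin} and Wei and Xu~\cite{WeiXu} for integer $\gamma$, and by Chen, Li, and Ou~\cite{ChenLiOu} and Li~\cite{Li} for real $\gamma\in(0,\frac n2)$.
Their proofs use reflections.
On a general positive Einstein manifold, V\'etois~\cite{Vetois} proved the analogue of Obata's theorem for $\gamma=2$; a fourth-order identity of Obata type had been found earlier on $S^4$ by Gursky~\cite{Gursky}.
Case and Gover~\cite[Section~4.2]{CaseGover} list the extension to higher orders as an open problem, and Lin and Wu~\cite{LinWu} recently settled the case $\gamma=3$.
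These results depend on local divergence identities whose length grows quickly with the order, and which have no evident counterpart when $\gamma$ is not an integer.

The purpose of this article is to treat all real orders by a single argument.
Let $(M^n,g)$ be closed and connected with $\Ric=(n-1)g$.
For $\gamma\in(0,\frac n2)$, set
\begin{equation}
\label{eqn:P}
P_{2\gamma}:=\frac{\Gamma(B+\frac12+\gamma)}{\Gamma(B+\frac12-\gamma)},\qquad B:=\sqrt{-\Delta+\tfrac{(n-1)^2}{4}} ,
\end{equation}
where $-\Delta\geq0$.
For integer $\gamma$ this is the GJMS operator~\cite{GJMS,Branson,Gover}.
For other $\gamma$ it is the fractional GJMS operator~\cite{GrahamZworski,ChangGonzalez} determined by the Einstein filling $dr^2+\sinh^2(r)\,g$; we take Equation~\eqref{eqn:P} as its definition.
The $Q$-curvature of $\hg=v^{-2}g$ is
\[
Q_{2\gamma}^{\hg}:=\frac{2}{n-2\gamma}\,v^{\frac n2+\gamma}P_{2\gamma}\bigl(v^{\gamma-\frac n2}\bigr).
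\]
All conformal factors are smooth and positive.
Our main result is the following:

\begin{theorem}
\label{main-thm}
For each $\delta>0$ there is an $n_0=n_0(\delta)$ with the following property.
Let $(M^n,g)$, $n\geq n_0$, be a closed connected manifold with $\Ric=(n-1)g$, and let $\gamma$ be a real number such that
\begin{equation}
\label{eqn:range}
1<\gamma\leq\Bigl(\frac12-\delta\Bigr)n .
\end{equation}
If $\hg\in[g]$ and $Q_{2\gamma}^{\hg}$ is constant, then $\hg$ is Einstein.
\end{theorem}

In particular, there is an absolute constant $C$ such that Obata's theorem holds in order $2\gamma>2$ whenever $n\geq C\gamma$.
Nothing is assumed about the Weyl tensor of $g$, or about the volume or scalar curvature of $\hg$.
The constant $n_0$ is effective, but we have not computed it.
We expect the conclusion to hold for all $\gamma<\frac n2$ in every dimension.
Our proof does not give this: it leaves out the low dimensions and the orders close to $n$.

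Theorem~\ref{main-thm} yields uniqueness for the higher-order and fractional Yamabe equations.

\begin{corollary}
\label{uniqueness}
Let $(M^n,g)$ and $\gamma$ be as in Theorem~\ref{main-thm}.
If $(M^n,g)$ is not isometric to the round sphere, then every smooth positive solution of
$P_{2\gamma}u=u^{\frac{n+2\gamma}{n-2\gamma}}$ is constant.
\end{corollary}

Most of our argument needs no restriction on the dimension.
Since $P_{2\gamma}$ is self-adjoint and $P_{2\gamma}(1)>0$, a constant $Q$-curvature is positive.
We may therefore rescale $\hg$ so that $Q_{2\gamma}^{\hg}=Q_{2\gamma}^g$.
The scalar curvature of $\hg$ is then bounded sharply from above in mean, and from below in the spectral sense.

\begin{theorem}
\label{two-estimates}
Let $(M^n,g)$, $n\geq5$, be a closed connected manifold with $\Ric=(n-1)g$, and let $\gamma\in(1,\frac n2)$.
Suppose that $\hg=v^{-2}g$ satisfies $Q_{2\gamma}^{\hg}=Q_{2\gamma}^g$.
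Then
\begin{equation}
\label{eqn:upper}
\int_M v^{-1}\Bigl(J(v)-\frac n2\Bigr)\dvol_{\hg}\leq0 ,
\end{equation}
with equality if and only if $\hg$ is Einstein.
Moreover, for all $f\in C^\infty(M)$,
\begin{equation}
\label{eqn:lower}
\int_M\Bigl(|\nabla f|_{\hg}^2+\frac{n-2}{2}\Bigl(J(v)-\frac n2\Bigr)f^2\Bigr)\dvol_{\hg}\geq0 .
\end{equation}
\end{theorem}

This gives a conditional result in the cases not covered by Theorem~\ref{main-thm}.

\begin{corollary}
\label{one-sign}
In the setting of Theorem~\ref{two-estimates}, if $J(v)-\frac n2$ does not change sign, then $\hg$ is Einstein.
\end{corollary}

We now describe the proof.
We never expand $P_{2\gamma}$.
Instead we write its inverse in terms of the heat kernel of the metric cone over $M$.
This cone is Ricci-flat, so Bismut's formula~\cite{Bismut,ElworthyLi} expresses the gradient and the Laplacian of an average of $v$ as first moments of a coupling between $M$ and the round sphere.
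We may then compare $v$ with the conformal factor of a round metric, as in the bathtub principle~\cite[Theorem~1.14]{LiebLoss}.
The outcome is a second-order differential inequality for each kernel in a large family.

We use two of these kernels.
The kernel of $P_{2\gamma}^{-1}$ itself gives Inequality~\eqref{eqn:upper}.
The second kernel solves an ordinary differential equation, chosen so that the uncontrolled nonlocal terms cancel.
It is a finite sum of powers when $\gamma$ is an integer, and it exists for every $\gamma>1$.
It produces an auxiliary metric with a pointwise lower bound on its scalar curvature, and hence Inequality~\eqref{eqn:lower}.
Finally, we use the auxiliary metric as a barrier to solve a second-order semilinear equation, and we apply Equation~\eqref{eqn:obata} to the solution.
Under Condition~\eqref{eqn:range} this reverses Inequality~\eqref{eqn:upper}, which forces equality.

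The remaining sections are arranged as follows.
Section~\ref{sec:heat} contains the heat kernel identities and the coupling.
Section~\ref{sec:pointwise} derives the differential inequality.
We prove Theorem~\ref{two-estimates} in Section~\ref{sec:estimates}, Theorem~\ref{main-thm} in Section~\ref{sec:proof}, and the two corollaries in Section~\ref{sec:applications}.

\section{Some heat kernel identities}
\label{sec:heat}

From now on $(M^n,g)$, $n\geq5$, is closed and connected with $\Ric=(n-1)g$, and $\gamma\in(1,\frac n2)$.
Derivatives and integrals are taken with respect to $g$.
Set
\[
a:=\frac n2-\gamma,\qquad b:=\frac n2+\gamma,\qquad \alpha:=\frac{n-2}{2},\qquad T_\gamma:=P_{2\gamma}(1)\,P_{2\gamma}^{-1}.
\]
Then $T_\gamma1=1$, and the equation $Q_{2\gamma}^{\hg}=Q_{2\gamma}^g$ reads
\begin{equation}
\label{eqn:main}
T_\gamma(v^{-b})=v^{-a}.
\end{equation}
The functional equation of the Gamma function gives
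\begin{equation}
\label{eqn:shift}
T_{\gamma-1}=\Bigl(1-\frac{\Delta}{a(b-1)}\Bigr)T_\gamma .
\end{equation}

Let $I_\nu$ be the modified Bessel function.
For $\lambda>0$ define
\[
H_\lambda:=(2\pi)^{\frac{n+1}{2}}\lambda^{-\frac{n-1}{2}}e^{-\lambda}I_B(\lambda).
\]
These operators make up the heat kernel of the cone over $M$; see Cheeger~\cite{Cheeger}.
On the round sphere, $H_\lambda$ has kernel $e^{-\lambda(1-x\cdot y)}$.

\begin{lemma}
\label{bessel}
Write $\Lambda:=\lambda\partial_\lambda$.
\begin{enumerate}
\item On each $L^2$-Sobolev space, $\|H_\lambda\|\leq C(1+\lambda)^{-n/2}$, and $\lambda^{n/2}H_\lambda\to(2\pi)^{n/2}$ strongly as $\lambda\to\infty$.
\item $-\Delta H_\lambda=\lambda(2\Lambda+n)H_\lambda+\Lambda(\Lambda+n-1)H_\lambda$.
\item $\int_0^\infty\lambda^aH_\lambda\dl=C_\gamma T_\gamma$, where $C_\gamma:=(2\pi)^{n/2}2^\gamma\Gamma(a)\Gamma(\gamma)/\Gamma(b)$.
\end{enumerate}
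\end{lemma}

\begin{proof}
Argue on each eigenspace of $B$.
The first claim holds because $I_\nu(\lambda)$ is positive and decreasing in $\nu\geq0$, is $O(\lambda^\nu)$ at zero, and is asymptotic to $e^\lambda/\sqrt{2\pi\lambda}$ at infinity.
The second is Bessel's equation $\Lambda^2I_\nu=(\lambda^2+\nu^2)I_\nu$.
The third is the case $z=\frac12-\gamma$ of the classical formula
\[
\int_0^\infty\lambda^{z}e^{-\lambda}I_\nu(\lambda)\dl=\frac{\Gamma(\nu+z)\Gamma(\frac12-z)}{2^z\sqrt\pi\,\Gamma(\nu+1-z)},\qquad -\nu<z<\tfrac12 . \qedhere
\]
\end{proof}

Given $x\in M$, let $S^n$ be the unit sphere of $\bR\oplus T_xM$, with its usual measure $d\sigma$.
We write its points as $(1-\tau,\xi)$, so that $0\leq\tau\leq2$ and $|\xi|^2=2\tau-\tau^2$.
The next lemma compares $M$ with this sphere.

\begin{lemma}
\label{coupling}
For each $x\in M$ there is a positive measure $\Pi$ on $(0,\infty)\times M\times S^n$ whose projection to $(0,\infty)\times S^n$ is $e^{-\lambda\tau}\frac{d\lambda}{\lambda}\,d\sigma$, and such that
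\begin{align*}
\int F\,d\Pi&=\int_0^\infty(H_\lambda F)(x)\dl,\\
\int\lambda\tau F\,d\Pi&=\int_0^\infty(H_\lambda\Lambda F)(x)\dl,\\
\int\lambda\xi F\,d\Pi&=\int_0^\infty\nabla(H_\lambda F)(x)\dl
\end{align*}
for all $F=F(\lambda,y)\in C_c^\infty((0,\infty)\times M)$.
Here $H_\lambda$ acts on $F(\lambda,\cdot)$.
\end{lemma}

\begin{proof}
The cone $(0,\infty)\times M$ with the metric $dr^2+r^2g$ is Ricci-flat.
Let $X_s=(r_s,y_s)$ be its Brownian motion started at $(1,x)$, with generator half the Laplacian.
Since $r_s$ is a Bessel process of dimension $n+1$, it is defined for all time.
Let $U_s$ be stochastic parallel transport, and let $W_s\in\bR\oplus T_xM$ be the anti-development, which is a Euclidean Brownian motion.
Since $\nabla(r\partial_r)$ is the identity, $U_s^{-1}(r\partial_r)=(1,0)+W_s$.
We may thus define $(\lambda,y,\tau,\xi)$ by
\[
X_1=(\lambda,y),\qquad (1,0)+W_1=\lambda(1-\tau,\xi).
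\]
Let $\Pi$ be the law of these variables divided by $(2\pi)^{-\frac{n+1}{2}}e^{-(1-\lambda)^2/2}\lambda^{n+1}$.
Its projection is as stated because $W_1$ is a standard Gaussian vector.

We claim that if $F\in C_c^\infty((0,\infty)\times M)$, then
\begin{equation}
\label{eqn:bismut}
\bE\,F(X_1)=KF(1,x),\qquad \bE\,[F(X_1)W_1]=(\partial_r,\nabla)KF(1,x),
\end{equation}
where
\[
KF(r,\cdot):=(2\pi)^{-\frac{n+1}{2}}\int_0^\infty e^{-(r-\lambda)^2/2}H_{r\lambda}F(\lambda,\cdot)\,\lambda^n\,d\lambda .
\]
To see this, let $-\Delta Y=j(j+n-1)Y$ with $j\geq0$.
Lichnerowicz' estimate implies that $j=0$ or $j\geq1$.
Hence, for $c>0$, the solution
\[
F_s:=(1+cs)^{-j-\frac{n+1}{2}}\exp\Bigl(-\frac{cr^2}{2(1+cs)}\Bigr)r^jY
\]
of the heat equation on the cone is bounded and has bounded gradient.
Weber's integral
$\int_0^\infty e^{-p\lambda^2/2}I_\nu(r\lambda)\lambda^{\nu+1}d\lambda=r^\nu p^{-\nu-1}e^{r^2/2p}$
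shows that $F_1=KF_0$.
By It\^o's formula,
\[
F_0(X_1)=F_1(1,x)+\int_0^1V_s\cdot dW_s,\qquad V_s:=U_s^{-1}\operatorname{grad}F_{1-s}(X_s).
\]
Since the cone is Ricci-flat, the Weitzenb\"ock formula shows that $V_s$ is a local martingale.
It is bounded, so $\bE\,[F_0(X_1)W_1]=\int_0^1\bE\,V_s\,ds=V_0$.
This proves Equation~\eqref{eqn:bismut} for $F=e^{-cr^2/2}r^jY$.
Uniqueness of Laplace transforms extends it to $F=\phi(r)Y$ with $\phi\in C_c^\infty(0,\infty)$, and an eigenfunction expansion proves the claim.

The first and third identities of the lemma are the first part and the tangential component of the second part of Equation~\eqref{eqn:bismut}.
The radial component of $W_1$ is $(\lambda-1)-\lambda\tau$, while
\[
\partial_r\big|_{r=1}\bigl(e^{-(r-\lambda)^2/2}H_{r\lambda}\bigr)=e^{-(1-\lambda)^2/2}\bigl((\lambda-1)H_\lambda+\Lambda H_\lambda\bigr).
\]
Integration by parts in $\lambda$ now gives the second identity.
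\end{proof}

For functions of $s\in(0,\infty)$, write $\sD:=s\frac{d}{ds}$.
Call a smooth function $f$ \emph{admissible} if there are $a',a''\in(0,\frac n2)$ such that $|\sD^jf|\leq C_j(s^{a'}+s^{a''})$ for all $j\geq0$.
Fix a positive $v\in C^\infty(M)$.
For admissible $f$ define
\[
\av{f}(x,t):=\int_0^\infty H_\lambda\bigl(v^{-n}f(\lambda tv)\bigr)(x)\dl,\qquad (x,t)\in M\times(0,\infty).
\]
By Lemma~\ref{bessel}, this function is smooth, and
\begin{equation}
\label{eqn:power}
t\partial_t\av f=\av{\sD f},\qquad \av{s^a}=C_\gamma t^a\,T_\gamma(v^{-b}).
\end{equation}
In $\nabla\av f$ and $\Delta\av f$ the variable $t$ is always held fixed.
We denote by $\av f_0$ the constant value of $\av f$ when $v\equiv1$ and $t=1$.

\begin{lemma}
\label{moments}
Fix $(x,t)$ and put $\omega:=\lambda tv(y)$.
If $f$ is admissible, then
\[
\int v(y)^{-n}f(\omega)\,d\Pi=\av f .
\]
In particular, $\av f>0$ if $f>0$.
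If $sf$ is also admissible, then
\begin{equation}
\label{eqn:moments}
\int\lambda\tau\,v(y)^{-n}f(\omega)\,d\Pi=\av{\sD f},\qquad\int\lambda\xi\,v(y)^{-n}f(\omega)\,d\Pi=\nabla\av f .
\end{equation}
Suppose that $k$ and $s\ell$ are admissible, where $\ell:=(\alpha-\sD)k$.
Then
\begin{equation}
\label{eqn:laplacian}
-\Delta\av k=2\int\lambda\,v(y)^{-n}\ell(\omega)\,d\Pi+\av{\sD(\sD-n+1)k}+At^\alpha v(x)^{-\alpha-2},
\end{equation}
where $A:=2(2\pi)^{n/2}\lim_{s\to\infty}s^{-\alpha}k(s)$.
\end{lemma}

\begin{proof}
Pick $\chi\in C_c^\infty[0,\infty)$ equal to one near zero, and set $\chi_R(\lambda):=\chi(\lambda/R)-\chi(R\lambda)$.
Applying Lemma~\ref{coupling} to $\chi_Rv^{-n}f(\lambda tv)$ and letting $R\to\infty$ gives the first three identities.

Lemma~\ref{bessel} implies that for compactly supported $F$,
\[
-\Delta\int_0^\infty H_\lambda F\dl=\int_0^\infty H_\lambda\bigl(2\lambda(\alpha-\Lambda)F+\Lambda(\Lambda-n+1)F\bigr)\dl .
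\]
Take $F=\chi_Rv^{-n}k(\lambda tv)$.
As $R\to\infty$, every term containing a derivative of $\chi_R$ tends to zero, except for
\begin{equation}
\label{eqn:boundary}
-2\int_0^\infty\Lambda\bigl(\chi(\lambda/R)\bigr)\,\lambda^{n/2}H_\lambda\bigl(\lambda^{-\alpha}v^{-n}k(\lambda tv)\bigr)\dl .
\end{equation}
The function $\sD(s^{-\alpha}k)=-s^{-\alpha}\ell$ and its $\sD$-derivatives decay like a negative power of $s$.
Thus the limit defining $A$ exists, and $\lambda^{-\alpha}v^{-n}k(\lambda tv)$ converges in $C^\infty(M)$.
By Lemma~\ref{bessel}, Expression~\eqref{eqn:boundary} tends to $At^\alpha v^{\alpha-n}=At^\alpha v^{-\alpha-2}$.
\end{proof}

\section{A pointwise inequality}
\label{sec:pointwise}

Let $c>0$, and let $\Theta\geq0$ be a random variable with $\bE\,\Theta^{\gamma-1}<\infty$.
The operator
\[
\mI f(\omega):=\omega^n\int_\omega^\infty f(s)s^{-n-1}\,ds
\]
preserves positivity and admissibility, and it commutes with $\sD$.
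Define
\begin{equation}
\label{eqn:kernels}
\begin{gathered}
q:=c\,s^a\,\bE(1+\Theta s)^{\gamma-1},\qquad m:=(\alpha-\sD)q=c(\gamma-1)s^a\,\bE(1+\Theta s)^{\gamma-2},\\
k:=\mI q,\qquad \ell:=\mI m=(\alpha-\sD)k,\qquad \beta:=\mI(sm).
\end{gathered}
\end{equation}
Since $\gamma>1$, these functions are positive and admissible, as are $sm$ and $s\ell$.
Note that $\sD\log(1+\Theta s)$ is nondecreasing and takes values in $[0,1]$.
It follows that
\begin{equation}
\label{eqn:log-derivatives}
ak\leq\sD k\leq\alpha k,\qquad\sD^2k\geq a\sD k,\qquad\sD m\geq a_0m,
\end{equation}
where $a_0:=\min\{a,\frac n2-2\}>0$.
In particular,
\[
h(s):=\frac{1}{m(s)}\int_0^sm(s')\frac{ds'}{s'}\quad\text{satisfies}\quad0<h\leq\frac1{a_0}.
\]

Let $A\geq0$ be as in Lemma~\ref{moments}.
For $|\epsilon|<a_0$ set
\begin{equation}
\label{eqn:Xi}
\Xi(\epsilon):=\frac2nA+c_n\int_0^\infty\!\!\int_0^\infty\bigl(s-(1-\epsilon h(s))r\bigr)_+^{\frac n2+1}\,\frac{m(s)}{s^{n+1}}\,r^\alpha e^{-2r}\,dr\,ds,
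\end{equation}
where $c_n:=2^{n+1}\int_{\bR^n}(1-|w|^2)_+\,dw$.
The function $\Xi$ is finite and $C^2$, and it does not depend on $v$.
Finally, for $(x,t)\in M\times(0,\infty)$ and $\vartheta\in T_xM$, set
\begin{equation}
\label{eqn:N}
\mN:=t^2\Bigl(-\Delta\av k+\frac n2\av{\sD k}+2\vartheta\cdot\nabla\av\ell+|\vartheta|^2\av{\sD\ell}\Bigr),\qquad\rho:=\frac{t}{v(x)} .
\end{equation}
We will see that $\mN$ is a lower bound for a scalar curvature.
The following estimate holds for every $v$, whether or not it solves Equation~\eqref{eqn:main}.

\begin{proposition}
\label{pointwise}
For all $x,t,\vartheta$, all $\eta>0$, and all $|\epsilon|<a_0$,
\begin{equation}
\label{eqn:pointwise}
\eta\mN+\eta^{-n/2}\Xi(\epsilon)\geq\av{2\beta-\sD\ell}+\epsilon\av\ell+\frac{n+2}{n}A\rho^{n/2}.
\end{equation}
Equality holds if $v\equiv1$, $t=\eta=1$, $\vartheta=0$, and $\epsilon=0$.
Moreover,
\begin{equation}
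\label{eqn:Xi-values}
\Xi(0)=\av{\sD k}_0,\qquad\Xi'(0)=\av\ell_0 .
\end{equation}
\end{proposition}

\begin{proof}
Define a function on $S^n$ by
\[
N:=1+\vartheta\cdot\xi+\frac12(|\vartheta|^2-1)\tau=\frac{|\xi+\tau\vartheta|^2}{2\tau}.
\]
Since $\sD(n-1-\sD)k-\sD\ell=\frac n2\sD k$, Lemma~\ref{moments} gives
\begin{equation}
\label{eqn:N-integral}
\mN=2t^2\int\lambda N\,v(y)^{-n}\ell(\omega)\,d\Pi+A\rho^{\frac n2+1}.
\end{equation}
Set $\widetilde\omega(s):=\eta t^2\lambda N+\frac12(1-\epsilon h(s))\lambda\tau$, which does not depend on $y$.
As $v(y)^{-n}\omega^n=(\lambda t)^n$ and $m>0$,
\begin{equation}
\label{eqn:bathtub}
2v(y)^{-n}\omega^n\int_\omega^\infty(\widetilde\omega(s)-s)\frac{m(s)}{s^{n+1}}\,ds\geq-2(\lambda t)^n\int_0^\infty(s-\widetilde\omega(s))_+\frac{m(s)}{s^{n+1}}\,ds .
\end{equation}
We integrate this with respect to $\Pi$.

Observe that $\sD\mI(hm)=\mI m=\ell$.
By Equations~\eqref{eqn:moments} and~\eqref{eqn:N-integral}, the left-hand side of Inequality~\eqref{eqn:bathtub} integrates to
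\[
\eta\bigl(\mN-A\rho^{\frac n2+1}\bigr)+\av{\sD\ell}-\epsilon\av\ell-2\av\beta .
\]
The right-hand side does not depend on $y$, so its integral is computed on $(0,\infty)\times S^n$.
In the coordinates $r:=\lambda\tau/2>0$ and $w:=\lambda\xi\in T_xM$ we have
\[
\lambda^{n-1}d\lambda\,d\sigma=\frac{dr\,dw}{r},\qquad\widetilde\omega(s)=\frac{\eta t^2|w+2r\vartheta|^2}{4r}+(1-\epsilon h(s))r .
\]
Integrating first in $w$ gives $-\eta^{-n/2}\bigl(\Xi(\epsilon)-\frac2nA\bigr)$.
Inequality~\eqref{eqn:pointwise} now follows from Young's inequality
\[
\eta\rho^{\frac n2+1}+\frac2n\eta^{-n/2}\geq\frac{n+2}{n}\rho^{n/2}.
\]

If $v\equiv1$, $t=\eta=1$, $\vartheta=0$, and $\epsilon=0$, then $\widetilde\omega=\lambda=\omega$ and $\rho=1$, so equality holds at each step.
In this case $\mN=\frac n2\av{\sD k}_0$.
The difference of the two sides of Inequality~\eqref{eqn:pointwise} is then stationary in $\eta$ and in $\epsilon$, which is Equation~\eqref{eqn:Xi-values}.
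\end{proof}

\section{Proof of Theorem~\ref{two-estimates}}
\label{sec:estimates}

Integrating Equation~\eqref{eqn:J} by parts shows that
\begin{equation}
\label{eqn:S}
S(v):=\int_Mv^{1-n}\bigl(|\nabla\log v|^2+1-v^{-2}\bigr)\dvol=\frac2n\int_Mv^{-n-1}\Bigl(J(v)-\frac n2\Bigr)\dvol .
\end{equation}
Thus Inequality~\eqref{eqn:upper} says that $S(v)\leq0$.
We prove it using the simplest kernel.

\begin{proposition}
\label{upper}
If $v$ solves Equation~\eqref{eqn:main}, then $S(v)\leq0$.
If $S(v)=0$, then $v^{-2}g$ is Einstein.
\end{proposition}

\begin{proof}
Take $\Theta=0$ and $c=b$ in Equation~\eqref{eqn:kernels}.
Then
\[
k=s^a,\qquad\ell=(\gamma-1)s^a,\qquad\beta=\frac{b(\gamma-1)}{b-1}s^{a+1},\qquad A=0 .
\]
Equations~\eqref{eqn:main} and~\eqref{eqn:power} give $\av k=C_\gamma t^av^{-a}$, and $\Xi(0)=aC_\gamma$ by Equation~\eqref{eqn:Xi-values}.
Choose $t=v(x)$ and $\vartheta=\nabla\log v(x)$.
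Then $\mN=aC_\gamma J(v)$ by Equation~\eqref{eqn:J}.
Since $C_{\gamma-1}=\frac{a(b-1)}{2(\gamma-1)}C_\gamma$, we also have
\[
2\av\beta=abC_\gamma z,\qquad z:=v^{a+1}T_{\gamma-1}(v^{1-b}).
\]
Proposition~\ref{pointwise} with $\epsilon=0$ therefore yields
\begin{equation}
\label{eqn:z}
\eta J(v)+\eta^{-n/2}+\gamma-1-bz\geq0\qquad\text{for all }\eta>0 .
\end{equation}

Next we use the self-adjointness of $T_{\gamma-1}$ and Equations~\eqref{eqn:main} and~\eqref{eqn:shift} to compute
\begin{align*}
\int_Mv^{-n-1}z\dvol&=\int_Mv^{1-b}\,T_{\gamma-1}(v^{-b})\dvol\\
&=\int_Mv^{1-b}\Bigl(1-\frac{\Delta}{a(b-1)}\Bigr)v^{-a}\dvol=S(v)+\int_Mv^{-n-1}\dvol .
\end{align*}
Together with Equation~\eqref{eqn:S} and the case $\eta=1$ of Inequality~\eqref{eqn:z}, this gives
\[
0\leq\int_Mv^{-n-1}\bigl(J(v)+\gamma-bz\bigr)\dvol=-\gamma S(v).
\]
If $S(v)=0$, then at every point the left-hand side of Inequality~\eqref{eqn:z} is minimized at $\eta=1$.
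Hence $J(v)=\frac n2$, and Equation~\eqref{eqn:obata} shows that $v^{-2}g$ is Einstein.
\end{proof}

We have no pointwise lower bound for the nonlocal term $z$.
Our second kernel is chosen so that no such term appears.
The random variable below has the form which Yor~\cite{Yor} found for exponential functionals of Brownian motion, though we do not use this fact.

\begin{lemma}
\label{special-kernel}
Let $U$ and $V$ be independent, with densities $a(1-u)^{a-1}$ on $(0,1)$ and $u^{b-2}e^{-u}/\Gamma(b-1)$ on $(0,\infty)$, respectively.
Take $\Theta=2U/V$ in Equation~\eqref{eqn:kernels}.
Then there is a constant $c'$ such that
\[
2\beta-\sD\ell=\frac n2\sD k-c's^a .
\]
\end{lemma}

\begin{proof}
Since $\gamma<b$, we have $\bE\,\Theta^{\gamma-1}<\infty$.
Fix $s$, and write $\phi(\theta):=(1+\theta s)^{\gamma-1}$ and $\sD_\theta:=\theta\partial_\theta$.
Integration by parts in $U$ gives
\[
\bE\bigl[2\phi'(\Theta)-V(a+\sD_\theta)\phi(\Theta)\bigr]=-a\phi(0)\,\bE V=-a(b-1).
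\]
Integration by parts in $V$ gives $\bE[Vf(\Theta)]=\bE[(b-1-\sD_\theta)f(\Theta)]$ for $f=(a+\sD_\theta)\phi$; the boundary term at zero vanishes because $\gamma<b$.
Therefore
\[
\bE\bigl[2\phi'(\Theta)-(a+\sD_\theta)(b-1-\sD_\theta)\phi(\Theta)\bigr]=-a(b-1).
\]
Now $q=cs^a\bE\,\phi(\Theta)$ and $sm=cs^a\bE\,\phi'(\Theta)$, and $\sD$ acts on $s^a\phi$ as $a+\sD_\theta$.
Hence
\[
2sm-\sD(n-1-\sD)q=-ca(b-1)s^a .
\]
Since $\sD(n-1-\sD)q=\sD m+\frac n2\sD q$, applying $\mI$ finishes the proof.
\end{proof}

For the rest of the article we use the kernel of Lemma~\ref{special-kernel}, with $c$ chosen so that $\av{\sD k}_0=1$.
Thus $\Xi(0)=1$.
We build the auxiliary metric by taking a Legendre transform of $\av k$ in the variable $\log t$.

\begin{proposition}
\label{barrier}
Suppose that $v$ solves Equation~\eqref{eqn:main}.
There are $\rho,d\in C^\infty(M)$, with $\rho>0$ and $|d|\leq1/a$, such that $\bv:=\rho e^{-d}v$ satisfies
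\begin{equation}
\label{eqn:barrier}
e^{2d}J(\bv)\geq\frac n2+2\bigl(\rho^{n/2}-1\bigr)+\alpha\epsilon d-\bigl(\Xi(\epsilon)-\Xi(0)-\epsilon\Xi'(0)\bigr)
\end{equation}
at every point and for all $|\epsilon|<a_0$.
\end{proposition}

\begin{proof}
Equations~\eqref{eqn:main} and~\eqref{eqn:power} give $\av{s^a}=C_\gamma\rho^a$, where $\rho=t/v$.
Proposition~\ref{pointwise} with $\eta=1$ and Lemma~\ref{special-kernel} then yield
\begin{equation}
\label{eqn:N-lower}
\mN\geq\frac n2\av{\sD k}+c_0\rho^{n/2}-c_1\rho^a+\epsilon\av\ell-\Xi(\epsilon),
\end{equation}
where $c_0$ and $c_1$ depend only on $n$ and $\gamma$.
To find them, take $v\equiv1$, $\vartheta=0$, and $\epsilon=0$.
Then Inequality~\eqref{eqn:N-lower} becomes
\[
\frac n2(t^2-1)\av{\sD k}+1-c_0t^{n/2}+c_1t^a\geq0,
\]
with equality at $t=1$.
Hence $c_0-c_1=1$ and $\frac n2c_0-ac_1=n$, so $c_1=\frac{n}{2\gamma}$.
Young's inequality $\rho^a\leq\frac{2a}{n}\rho^{n/2}+\frac{2\gamma}{n}$ now gives
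\begin{equation}
\label{eqn:young}
c_0\rho^{n/2}-c_1\rho^a\geq2\rho^{n/2}-1 .
\end{equation}

We return to the given solution $v$, and write $K_j:=\av{\sD^jk}$.
By Inequality~\eqref{eqn:log-derivatives}, $t\partial_tK_1=K_2\geq aK_1>0$.
Thus $K_1$ increases from $0$ to $\infty$ with $t$, and there is a unique smooth function $t(x)$ with $K_1(x,t(x))=1$.
From now on everything is evaluated at $(x,t(x))$, after any differentiation at fixed $t$.
Set
\[
d:=K_0-\av k_0,\qquad\bv:=te^{-d}.
\]
Both $K_0$ and $\av k_0$ lie in $[1/\alpha,1/a]$ by Inequality~\eqref{eqn:log-derivatives}, so $|d|\leq1/a$.
Since $\av\ell=\alpha K_0-K_1$, we have $\av\ell-\av\ell_0=\alpha d$.
By Equation~\eqref{eqn:Xi-values} and Inequalities~\eqref{eqn:N-lower} and~\eqref{eqn:young}, $\mN$ is at least the right-hand side of Inequality~\eqref{eqn:barrier}, for any $\vartheta$.

It remains to show that $e^{2d}J(\bv)\geq\mN$ when $\vartheta=\nabla\log\bv$.
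The chain rule gives
\[
\nabla\log t=-\frac{\nabla K_1}{K_2},\qquad\vartheta=-\nabla K_0,\qquad\Delta\log\bv=-\Delta K_0+\frac{|\nabla K_1|^2}{K_2}.
\]
Equation~\eqref{eqn:N} therefore reads
\[
t^{-2}\mN=-\Delta K_0+\frac n2-\alpha|\vartheta|^2-2\vartheta\cdot\nabla K_1-K_2|\vartheta|^2 .
\]
Comparing with Equation~\eqref{eqn:J}, we conclude that
\[
\bv^{-2}J(\bv)-t^{-2}\mN=\frac{|\nabla K_1+K_2\vartheta|^2}{K_2}\geq0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two-estimates}]
Take $\epsilon=0$ in Proposition~\ref{barrier}.
Since $1-\frac4n+\frac4n\rho^{n/2}\geq\rho^2$, we obtain $\bv^{-2}J(\bv)\geq\frac n2v^{-2}$.
Equivalently, the positive function $\bv^{-\alpha}$ is a supersolution of
\[
-\Delta+\frac{n\alpha}{2}\bigl(1-v^{-2}\bigr).
\]
This operator is therefore nonnegative.
By the conformal covariance of the conformal Laplacian, this is Inequality~\eqref{eqn:lower}.

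Proposition~\ref{upper} gives Inequality~\eqref{eqn:upper}, and shows that $\hg$ is Einstein in the case of equality.
Conversely, if $\hg$ is Einstein, then $J(v)$ is constant.
Inequality~\eqref{eqn:upper} and Inequality~\eqref{eqn:lower} with $f=1$ then force $J(v)=\frac n2$, so equality holds.
\end{proof}

\section{Proof of Theorem~\ref{main-thm}}
\label{sec:proof}

By Proposition~\ref{upper}, it is enough to show that $S(v)\geq0$.
We first use the parameter $\epsilon$ to make the bound $\bv^{-2}J(\bv)\geq\frac n2v^{-2}$ quantitatively strict wherever $\bv\neq v$.
For $\mu>0$ write
\[
L_\mu(y):=\frac1\mu\log\cosh(\mu y).
\]
This function is convex in $y$, nondecreasing in $\mu$, and at most $\mu y^2/2$.

\begin{lemma}
\label{strict}
Let $0<\delta\leq\frac14$.
There is a $\mu=\mu(\delta)>0$ with the following property.
Suppose that $n\geq\max\{16,2/\delta\}$, that Condition~\eqref{eqn:range} holds, and that $v$ solves Equation~\eqref{eqn:main}.
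Then the function $\bv$ of Proposition~\ref{barrier} satisfies
\begin{equation}
\label{eqn:strict}
\bv^{-2}J(\bv)\geq\frac n2v^{-2}\exp\Bigl(\frac2nL_\mu\Bigl(n\log\frac v\bv\Bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Note that $a\geq a_0\geq\delta n\geq2$.
We begin by bounding $\Xi''$.
Let $Z(\kappa)$ be the second summand of Equation~\eqref{eqn:Xi} with $1-\epsilon h(s)$ replaced by a constant $\kappa>0$, and let $\kappa_0:=1-1/a_0$.
Since $0<h\leq1/a_0$, differentiating under the integral gives
\[
\Xi''(\epsilon)\leq a_0^{-2}Z''(\kappa_0)\qquad\text{for }|\epsilon|\leq1 .
\]
The substitution $s\mapsto\kappa s$ turns $Z(\kappa)$ into $Z(1)$ with $m(s)$ replaced by $\kappa^{-\alpha}m(\kappa s)$.
Hence $Z$ is a positive superposition of the functions $\phi(\kappa)=\kappa^{1-\gamma}(1+p\kappa)^{\gamma-2}$, $p\geq0$.
Each of these satisfies
\[
0\leq-\kappa\phi'\leq\gamma\phi,\qquad\kappa^2\phi''\leq3\gamma^2\phi .
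\]
Also $Z(1)\leq\Xi(0)=1$, $\kappa_0\geq e^{-2/a_0}$, and $\gamma+2\leq n$.
Therefore
\[
\Xi''(\epsilon)\leq3\gamma^2a_0^{-2}\kappa_0^{-\gamma-2}\leq K:=3\delta^{-2}e^{2/\delta}\qquad\text{for }|\epsilon|\leq1 .
\]

Fix a point of $M$, and put $y_1:=-n\log\rho$ and $y_2:=nd$.
Then $n\log(v/\bv)=y_1+y_2$ and $|y_2|\leq1/\delta$.
Take $\epsilon=\alpha d/K\in[-1,1]$ in Inequality~\eqref{eqn:barrier}.
Since $\alpha\geq n/4$, we find that
\[
\frac{2v^2J(\bv)}{n\bv^2}\geq\rho^{-2}\Bigl(1+\frac{2u}{n}\Bigr),\qquad u:=2\bigl(e^{-y_1/2}-1\bigr)+\frac{y_2^2}{32K}>-2 .
\]
The quantity $\frac n2\log(1+\frac{2u}{n})$ is nondecreasing in $n$, so we may replace $n$ by $16$ in it.
Using also the concavity of the logarithm, we obtain
\begin{align*}
\frac n2\log\frac{2v^2J(\bv)}{n\bv^2}&\geq y_1+8\log\Bigl(\frac12\cdot\frac{1+e^{-y_1/2}}{2}+\frac12\Bigl(1+\frac{y_2^2}{128K}\Bigr)\Bigr)\\
&\geq L_{1/4}(y_1)+4\log\Bigl(1+\frac{y_2^2}{128K}\Bigr).
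\end{align*}
Choose $\mu\leq\frac18$ so small that the last term is at least $\mu y_2^2$ whenever $|y_2|\leq1/\delta$.
The right-hand side is then at least
\[
L_{2\mu}(y_1)+L_{2\mu}(y_2)=\tfrac12L_\mu(2y_1)+\tfrac12L_\mu(2y_2)\geq L_\mu(y_1+y_2). \qedhere
\]
\end{proof}

The last step involves only the scalar curvature, and the order $\gamma$ plays no role in it.

\begin{proposition}
\label{reverse}
For each $\mu>0$ there is an $n_1=n_1(\mu)$ with the following property.
If $n\geq n_1$ and the positive functions $v,\bv\in C^\infty(M)$ satisfy Inequality~\eqref{eqn:strict}, then $S(v)\geq0$.
\end{proposition}

\begin{proof}
In this proof, $c$ and $C$ are positive constants which depend only on $\mu$.

The function $\Psi_0(y):=y-L_\mu(y)$ has derivative in $(0,2)$ and supremum $\mu^{-1}\log2$.
Fix a smooth function $\Psi$ with $\Psi_0\leq\Psi\leq\mu^{-1}\log2$ which equals $\Psi_0$ for $y\leq\mu^{-1}$ and is constant for $y\geq\mu^{-1}+1$.
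There is a $c$ such that
\begin{equation}
\label{eqn:gap}
y-\Psi(y)\geq c\,\chi(y),\qquad\chi(y):=\frac{y^2}{1+y^2}.
\end{equation}
Define functions of $\psi\in\bR$ by
\begin{align*}
G(\psi)&:=\exp\Bigl(2\psi-\frac2n\Psi(n\psi)\Bigr),\\
\Omega(\psi)&:=\Psi'(n\psi)\exp\Bigl((n-1)\psi-\frac2n\Psi(n\psi)\Bigr),\\
\Phi(\psi)&:=\exp\Bigl(-\frac{2c}{n}\chi(n\psi)\Bigr).
\end{align*}
Then $\Phi\leq1\leq\Phi G$ by Inequality~\eqref{eqn:gap}.

We first turn Inequality~\eqref{eqn:strict} into an equation.
Consider
\[
-\Delta f+\frac{n\alpha}{2}f=\frac{n\alpha}{2}v^{-2}\,G\bigl(\log v+\alpha^{-1}\log f\bigr)f .
\]
Since $\Psi\geq\Psi_0$, Inequality~\eqref{eqn:strict} implies that $\bv^{-\alpha}$ is a supersolution.
Since $G(\psi)\to\infty$ as $\psi\to-\infty$, every small positive constant is a subsolution.
The method of sub- and supersolutions~\cite{KazdanWarner} gives a smooth positive solution $f$.
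Write $f=v_1^{-\alpha}$, $\psi:=\log(v/v_1)$, and $\theta:=\nabla\log v$.
Then $\nabla\log v_1=\theta-\nabla\psi$ and
\begin{equation}
\label{eqn:v1}
\Delta\log v_1-\alpha|\nabla\log v_1|^2+\frac n2=\frac n2v^{-2}G(\psi).
\end{equation}

We draw two consequences from Equation~\eqref{eqn:v1}.
Multiplying it by $v^{1-n}\Phi(\psi)$ and integrating by parts gives
\begin{multline}
\label{eqn:test}
0=\int_Mv^{1-n}\Bigl(\frac n2\Phi\bigl(|\theta|^2+1-v^{-2}G\bigr)\\
-(\Phi+\Phi')\,\theta\cdot\nabla\psi-(\alpha\Phi-\Phi')|\nabla\psi|^2\Bigr)\dvol .
\end{multline}
Equation~\eqref{eqn:v1} also says that $J(v_1)=\frac n2\exp(-\frac2n\Psi(n\psi))$.
Applying Equation~\eqref{eqn:obata} to $v_1$ thus gives
\begin{equation}
\label{eqn:obata-v1}
0\leq\int_Mv^{1-n}\,\Omega\,\bigl(\theta\cdot\nabla\psi-|\nabla\psi|^2\bigr)\dvol .
\end{equation}
Subtract the right-hand sides of \eqref{eqn:test} and~\eqref{eqn:obata-v1} from $\frac n2S(v)$, and discard the nonnegative terms $\frac n2(1-\Phi)$ and $\frac n2v^{-2}(\Phi G-1)$ of the integrand.
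This leaves
\begin{multline}
\label{eqn:quadratic}
\frac n2S(v)\geq\int_Mv^{1-n}\Bigl(\frac n2(1-\Phi)|\theta|^2+(\Phi+\Phi'-\Omega)\,\theta\cdot\nabla\psi\\
+(\alpha\Phi-\Phi'+\Omega)|\nabla\psi|^2\Bigr)\dvol .
\end{multline}

We estimate the coefficients as functions of $y=n\psi$.
For $y\leq0$ we have $\Psi(y)\geq2y$, and so $0\leq\Omega\leq2$ because $n\geq5$.
For $y\geq\mu^{-1}+1$ we have $\Omega=0$.
On bounded intervals of $y$, both $\Omega$ and its $y$-derivative are bounded independently of $n$, and $\Omega=1$ at $y=0$.
Hence $(\Omega-1)^2\leq C\chi(y)$.
Moreover, $\Phi'=-2c\chi'(y)\Phi$ and $(\chi')^2\leq4\chi$.
It follows that for all sufficiently large $n$,
\[
\frac n2(1-\Phi)\geq\frac c2\chi(y),\qquad(\Phi+\Phi'-\Omega)^2\leq C\chi(y),\qquad\alpha\Phi-\Phi'+\Omega\geq\frac n4 .
\]
If also $cn\geq2C$, then the quadratic form in Inequality~\eqref{eqn:quadratic} is nonnegative.
Thus $S(v)\geq0$.
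\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
We may assume that $\delta\leq\frac14$.
Let $\mu$ be given by Lemma~\ref{strict}, and set $n_0:=\max\{16,2/\delta,n_1(\mu)\}$.
After rescaling, $\hg=v^{-2}g$ with $v$ a solution of Equation~\eqref{eqn:main}.
Lemma~\ref{strict} and Proposition~\ref{reverse} give $S(v)\geq0$.
By Proposition~\ref{upper}, $S(v)=0$ and $\hg$ is Einstein.
\end{proof}

\section{Applications}
\label{sec:applications}

We finish with the two corollaries stated in the introduction.
The first uses a second theorem of Obata~\cite{Obata}: on a closed connected Einstein manifold which is not a round sphere, every conformal Einstein metric is a constant multiple of the given one.

\begin{proof}[Proof of Corollary~\ref{uniqueness}]
The metric $u^{\frac{4}{n-2\gamma}}g$ has constant $Q$-curvature of order $2\gamma$.
It is Einstein by Theorem~\ref{main-thm}, and so $u$ is constant.
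\end{proof}

\begin{proof}[Proof of Corollary~\ref{one-sign}]
If $J(v)\geq\frac n2$, then Inequality~\eqref{eqn:upper} gives $J(v)=\frac n2$.
If $J(v)\leq\frac n2$, then Inequality~\eqref{eqn:lower} with $f=1$ gives the same.
In both cases Equation~\eqref{eqn:obata} shows that $\hg$ is Einstein.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bismut}
J.-M. Bismut, \emph{Large deviations and the Malliavin calculus}, Progress in Mathematics, vol.~45, Birkh\"auser, Boston, 1984.

\bibitem{Branson}
T.~P. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3671--3742.

\bibitem{CaseGover}
J.~S. Case and A.~R. Gover, \emph{The GJMS operators in geometry, analysis, and physics}, survey article, 2025.

\bibitem{ChangGonzalez}
S.-Y.~A. Chang and M.~d.~M. Gonz\'alez, \emph{Fractional Laplacian in conformal geometry}, Adv. Math. \textbf{226} (2011), 1410--1432.

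\bibitem{Cheeger}
J. Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. \textbf{18} (1983), 575--657.

\bibitem{ChenLiOu}
W. Chen, C. Li, and B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. \textbf{59} (2006), 330--343.

\bibitem{ElworthyLi}
K.~D. Elworthy and X.-M. Li, \emph{Formulae for the derivatives of heat semigroups}, J. Funct. Anal. \textbf{125} (1994), 252--286.

\bibitem{Gover}
A.~R. Gover, \emph{Laplacian operators and $Q$-curvature on conformally Einstein manifolds}, Math. Ann. \textbf{336} (2006), 311--334.

\bibitem{GJMS}
C.~R. Graham, R. Jenne, L.~J. Mason, and G.~A.~J. Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. (2) \textbf{46} (1992), 557--565.

\bibitem{GrahamZworski}
C.~R. Graham and M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. \textbf{152} (2003), 89--118.

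\bibitem{Gursky}
M.~J. Gursky, \emph{Uniqueness of the functional determinant}, Comm. Math. Phys. \textbf{189} (1997), 655--665.

\bibitem{KazdanWarner}
J.~L. Kazdan and F.~W. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. \textbf{10} (1975), 113--134.

\bibitem{Li}
Y.~Y. Li, \emph{Remark on some conformally invariant integral equations: the method of moving spheres}, J. Eur. Math. Soc. \textbf{6} (2004), 153--180.

\bibitem{LiebLoss}
E.~H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Graduate Studies in Mathematics, vol.~14, Amer. Math. Soc., Providence, 2001.

\bibitem{Lin}
C.-S. Lin, \emph{A classification of solutions of a conformally invariant fourth order equation in $\mathbb{R}^n$}, Comment. Math. Helv. \textbf{73} (1998), 206--231.

\bibitem{LinWu}
D. Lin and W. Wu, \emph{Rigidity of conformal metrics with constant sixth-order $Q$-curvature}, preprint, arXiv:2610.06573.

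\bibitem{Obata}
M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971/72), 247--258.

\bibitem{Vetois}
J. V\'etois, \emph{Uniqueness of conformal metrics with constant $Q$-curvature on closed Einstein manifolds}, Potential Anal. \textbf{61} (2024), 485--500.

\bibitem{WeiXu}
J. Wei and X. Xu, \emph{Classification of solutions of higher order conformally invariant equations}, Math. Ann. \textbf{313} (1999), 207--228.

\bibitem{Yor}
M. Yor, \emph{Sur certaines fonctionnelles exponentielles du mouvement brownien r\'eel}, J. Appl. Probab. \textbf{29} (1992), 202--208.

\end{thebibliography}
\end{document}
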